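\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bA}{\bm A}
\newcommand{\bB}{\bm B}
\newcommand{\bE}{\bm E}
\newcommand{\bF}{\bm F}
\newcommand{\bH}{\bm H}
\newcommand{\bI}{\bm I}
\newcommand{\bM}{\bm M}
\newcommand{\bP}{\bm P}
\newcommand{\bQ}{\bm Q}
\newcommand{\bS}{\bm S}
\newcommand{\bW}{\bm W}
\newcommand{\bX}{\bm X}
\newcommand{\bY}{\bm Y}
\newcommand{\bZ}{\bm Z}
\newcommand{\bu}{\bm u}
\newcommand{\bx}{\bm x}
\newcommand{\by}{\bm y}
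\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sH}{\mathcal{H}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Ent}{Ent}

\title{Lehner's formula, complementary slackness, and the optimal error in intrinsic freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Bandeira, Boedihardjo, and van Handel (2023) bounded the expected norm of an arbitrary $d \times d$ Hermitian Gaussian matrix $\bX$ by the norm of an associated free operator $\fX$ plus an error $C\sqrt{v\sigma}\,(\log d)^{3/4}$. Here $\sigma^2$ is the norm of the matrix variance and $v^2$ is the norm of the covariance of the entries. They asked whether the error can be reduced to $Cv\sqrt{\log d}$, which would be best possible. We first show that it can:
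\[ \EE\lambda_{\max}(\bX) \leq \lambda_{\max}(\fX) + v\big(2 + \sqrt{8\log d}\big). \]
The proof turns a regularization of Lehner's formula into a supermartingale. Its drift is controlled by the complementary slackness relation from Kunisky's (2026) treatment of that formula as a semidefinite program.

We then use the dual program to prove a lower bound on $\EE\lambda_{\max}(\bX)$ whose error does not depend on the dimension, and we exclude outliers inside the gaps of the spectrum of $\fX$. As a result, strong asymptotic freeness and the Baik--Ben Arous--P\'ech\'e transition hold for isotropic Gaussian matrices whenever $v = o((\log d)^{-1/2})$. This replaces the condition $v = o((\log d)^{-3/2})$ and cannot be weakened. We also extend the upper bound to sums of independent random matrices.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Intrinsic freeness}

Fix Hermitian matrices $\bA_0, \bA_1, \dots, \bA_n \in \CC^{d \times d}$. Let $g_1, \dots, g_n$ be independent standard real Gaussians, and let $\fs_1, \dots, \fs_n$ be a free semicircular family in a $C^*$-algebra with a faithful trace $\tau$. Our subject is the comparison of
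\[ \bX := \bA_0 + \sum_{i=1}^n g_i\bA_i \qquad\text{with}\qquad \fX := \bA_0 \otimes 1 + \sum_{i=1}^n \bA_i \otimes \fs_i. \]
Every Hermitian matrix with jointly Gaussian entries has the first form, and $\fX$ is called its \emph{free model}. We set
\begin{equation}
\label{eq:params}
\Lambda := \lambda_{\max}(\fX), \qquad \sigma^2 := \Big\|\sum_{i=1}^n \bA_i^2\Big\|, \qquad v := \max_{c \in \CC^n,\ \|c\| = 1}\Big\|\sum_{i=1}^n c_i\bA_i\Big\|_F.
\end{equation}
Equivalently, $v^2$ is the operator norm of the $d^2 \times d^2$ covariance matrix of the entries of $\bX$. We assume $v > 0$, since otherwise $\bX$ is deterministic.

When $\bA_0 = \bm 0$, the noncommutative Khintchine inequality places $\EE\|\bX\|$ between constant multiples of $\sigma$ and of $\sigma\sqrt{\log(2d)}$, while $\|\fX\| \leq 2\sigma$. Building on \cite{HT05,Tro18,BB21}, the theory of \emph{intrinsic freeness} shows that the free model gives the right answer once $v$ is small.

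\begin{theorem}[{\cite[Theorem 1.2]{BBvH23}, \cite[Corollary 2.3]{BCSvH24}}]
\label{thm:prior}
There is a universal constant $C$ such that, for $d \geq 2$,
\[ \EE\|\bX\| \leq \|\fX\| + C\sqrt{v\sigma}\,(\log d)^{3/4} \qquad\text{and}\qquad |\EE\lambda_{\max}(\bX) - \Lambda| \leq C\sqrt{v\sigma}\,(\log d)^{3/4}. \]
\end{theorem}

The error is $o(\sigma)$ when $v/\sigma = o((\log d)^{-3/2})$, and this hypothesis recurs in the applications of the theory. For centered matrices with independent entries, the weaker condition $v/\sigma = o((\log d)^{-1/2})$ was already known to give $\EE\|\bX\| \leq (2 + o(1))\sigma$ \cite{BvH16}. The argument there compares moments with those of a Wigner matrix and relies on independence. Section 8 of \cite{BBvH23} asks whether every Gaussian matrix satisfies
\begin{equation}
\label{eq:question}
\EE\|\bX\| \leq \|\fX\| + Cv\sqrt{\log d}.
\end{equation}
This asks for a smaller power of the logarithm and also for the removal of $\sigma$ from the error. To our knowledge, Theorem~\ref{thm:prior} has remained the best general bound of this kind.

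\subsection{Lehner's formula and its dual}

The number $\Lambda$ solves a finite-dimensional convex problem. Define
\[ \Phi(\bY) := \sum_{i=1}^n \bA_i\bY\bA_i. \]

\begin{theorem}[{\cite{Leh99}, \cite[Section 1.3.1]{Kun26}}]
\label{thm:lehner}
We have
\begin{align}
\Lambda &= \inf_{\bZ \succ \bm 0} \lambda_{\max}\big(\bA_0 + \bZ^{-1} + \Phi(\bZ)\big) \label{eq:primal} \\
&= \max_{\bS \succeq \bm 0,\ \Tr \bS = 1} \Big\{\langle \bA_0, \bS\rangle + 2\|\bS^{1/2}\Phi(\bS)^{1/2}\|_*\Big\}. \label{eq:dual}
\end{align}
\end{theorem}

The first line is Lehner's formula. Kunisky \cite{Kun26} identified the two lines with a dual pair of semidefinite programs and showed that optimizers obey the complementary slackness relation
\begin{equation}
\label{eq:slack}
\bS = \bZ\Phi(\bS)\bZ.
\end{equation}
In that work, \eqref{eq:slack} is used to build dual certificates for spiked models, and $\bS$ is interpreted as the first derivative of $\Lambda$ in $\bA_0$. The passage from $\fX$ to $\bX$ is supplied there by Theorem~\ref{thm:prior}. We observe that \eqref{eq:slack} also controls the \emph{second} derivative, precisely enough to make this passage with the optimal error.

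\subsection{Main results}

\subsubsection{Spectral edges}

Our main theorem proves \eqref{eq:question}, in the stronger form of a bound on exponential moments.

\begin{theorem}[Optimal upper bound]
\label{thm:upper}
For every $\theta > 0$,
\begin{equation}
\label{eq:mgf}
\EE\Tr e^{\theta\bX} \leq d\exp\big(\theta(\Lambda + 2v) + 2\theta^2v^2\big).
\end{equation}
Consequently $\PP[\lambda_{\max}(\bX) \geq \Lambda + 2v + t] \leq d\,e^{-t^2/(8v^2)}$ for all $t \geq 0$, and
\[ \EE\lambda_{\max}(\bX) \leq \Lambda + v\big(2 + \sqrt{8\log d}\big), \qquad \EE\|\bX\| \leq \|\fX\| + v\big(2 + \sqrt{8\log(2d)}\big). \]
\end{theorem}

\begin{remark}[Sharpness]
For $\bX = \mathrm{Diag}(g_1, \dots, g_d)$ we have $v = 1$, $\Lambda = 2$, and $\EE\lambda_{\max}(\bX) = (1 + o(1))\sqrt{2\log d}$. The error term is therefore optimal up to a factor of $2$ as $d \to \infty$. Examples with $v \ll \sigma$ are obtained by taking the direct sum with an independent Wigner block and shifting the diagonal block by a large multiple of the identity.
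\end{remark}

\begin{remark}[Prior work]
Potentials built from Lehner's formula, with a free part that shrinks as variables are fixed, were used to choose signs in matrix discrepancy problems by Kathuria \cite{Kat26a,Kat26b} and by Ezeunala and Jiang \cite{EJ26}. Wang, Lau, and Zhou \cite{WLZ26} derandomize inequalities like Theorem~\ref{thm:prior} by gradually replacing the free model with a matrix. Our potential belongs to this family, and our way of moving $\bZ$ descends from the barrier method of \cite{BSS12}. The trace exponential is the standard tool of \cite{AW02,Tro12}, and a bound of the shape \eqref{eq:mgf} for the Gaussian unitary ensemble appears in \cite{HT03}. The new ingredient is the drift estimate of Lemma~\ref{lem:drift}, which involves neither $\sigma$ nor $d$.
\end{remark}

In the opposite direction, no logarithm is needed.

\begin{theorem}[Dimension-free lower bound]
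\label{thm:lower}
We have $\EE\lambda_{\max}(\bX) \geq \Lambda - 14\,\sigma^{1/5}v^{4/5}$.
\end{theorem}

\noindent
For $v \leq \sigma$ this also improves the dependence on $v$ in Theorem~\ref{thm:prior}.

\subsubsection{Outliers}

The next result treats all gaps in the spectrum of $\fX$. The normalization can always be arranged by scaling.

\begin{theorem}[Spectral inclusion]
\label{thm:gaps}
For each $\varepsilon \in (0, 1]$ there are $C, c > 0$, depending only on $\varepsilon$, such that whenever $\|\bA_0\| \leq 1$ and $\sigma \leq 1$,
\[ \PP\big[\spec(\bX) \not\subseteq \spec(\fX) + [-\varepsilon, \varepsilon]\big] \leq Cd\,e^{-c/v^2}. \]
\end{theorem}

For centered models, the same method bounds the excess of the norm over $2\sigma$ on the Tracy--Widom scale. Bounds of this kind were proved for independent entries in \cite{BrvH24b}.

\begin{theorem}[Small deviations]
\label{thm:tw}
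If $\bA_0 = \bm 0$ and $1 \leq t \leq \sigma^2/v^2$, then
\[ \PP\Big[\|\bX\| \geq 2\sigma + 6\sigma\big(v^2t/\sigma^2\big)^{2/3}\Big] \leq 4d\,e^{-2t}. \]
\end{theorem}

\begin{remark}[What is not proved]
We do not determine the best constant in Theorem~\ref{thm:upper}. We also do not know whether the error in Theorem~\ref{thm:lower} can be replaced by $Cv$, or whether Theorem~\ref{thm:gaps} holds with $c$ of order $\varepsilon^2$. Our proof gives a higher power of $\varepsilon$.
\end{remark}

\subsubsection{Applications}

Call a centered Hermitian Gaussian matrix $\bH$ \emph{isotropic} if $\EE\bH^2 = \bI$, and write $v(\bH)$ for its parameter $v$. The next two statements were proved in \cite[Theorem 2.10]{BBvH23} and \cite[Theorem 3.1]{BCSvH24} under the hypothesis $v = o((\log d)^{-3/2})$.

\begin{corollary}[Strong asymptotic freeness]
\label{cor:strong}
For each $d$, let $\bH_1, \dots, \bH_r$ be independent isotropic $d \times d$ Gaussian matrices, with $r$ fixed and $v(\bH_k) = o((\log d)^{-1/2})$ for each $k$. Then, for every noncommutative polynomial $p$,
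\[ \|p(\bH_1, \dots, \bH_r)\| \to \|p(\fs_1, \dots, \fs_r)\| \quad\text{in probability.} \]
\end{corollary}

\begin{corollary}[Spiked matrix models]
\label{cor:bbp}
For each $d$, let $\bH$ be a real isotropic $d \times d$ Gaussian matrix with $v(\bH) = o((\log d)^{-1/2})$, and let $\bu \in \RR^d$ be a deterministic unit vector. Fix $\beta > 0$ and let $\widehat{\bu}$ be a unit leading eigenvector of $\beta\bu\bu^{\top} + \bH$. Put $B(\beta) := 2$ for $\beta \leq 1$ and $B(\beta) := \beta + \beta^{-1}$ for $\beta > 1$. Then, in probability,
\[ \lambda_{\max}(\beta\bu\bu^{\top} + \bH) \to B(\beta), \qquad \langle \bu, \widehat{\bu}\rangle^2 \to \max\{0, 1 - \beta^{-2}\}. \]
\end{corollary}

\begin{remark}[Necessity of the hypothesis]
Neither corollary holds under $v = O((\log d)^{-1/2})$. Let $\bH$ be block diagonal, with independent normalized blocks from the Gaussian orthogonal ensemble of size $k \sim K\log d$, so that $v^2 = 2/(k+1)$. By \cite{BDG01}, a given block has an eigenvalue above $2 + t$ with probability $e^{-k(I(t) + o(1))}$, where $I(t) \to 0$ as $t \to 0$. There are $e^{k/K + o(k)}$ blocks. For any fixed $K$, the largest eigenvalue therefore stays bounded away from $2$.
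\end{remark}

Finally, our upper bound combines well with the comparison method of Tropp \cite{Tro26}.

\begin{corollary}[Independent sums]
\label{cor:sums}
The following hold.
\begin{enumerate}
\item Theorem~\ref{thm:upper} remains true if the $g_i$ are replaced by independent real variables $\xi_i$ with $\EE e^{x\xi_i} \leq e^{x^2/2}$ for all $x \in \RR$, such as random signs.
\item Let $\bY = \bA_0 + \sum_k \bW_k$ be a finite sum, where the $\bW_k$ are independent, centered, square-integrable Hermitian matrices with $\lambda_{\max}(\bW_k) \leq R$ for some $R > 0$. Let $\Lambda, \sigma, v$ be the parameters of the Gaussian matrix with the same mean and covariance as $\bY$. Then, for all $t > 0$,
\[ \PP\Big[\lambda_{\max}(\bY) \geq \Lambda + 3v + \sqrt{(12v^2 + 2R\sigma)\,t} + Rt\Big] \leq d\,e^{-t}. \]
\end{enumerate}
\end{corollary}

\noindent
Thus $\lambda_{\max}(\bY) \leq \Lambda + o(\sigma)$ with high probability once $v\sqrt{\log d}$ and $R\log d$ are $o(\sigma)$. The corresponding bound of \cite{BrvH24a} needs $v(\log d)^{3/2}$ and $R(\log d)^2$ to be $o(\sigma)$.

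\section{Preliminaries}

\subsection{Notation}

Bold letters denote matrices and vectors, and Fraktur letters denote operators on larger spaces. A scalar added to a matrix or operator stands for that multiple of the identity. The symbols $\|\cdot\|$, $\|\cdot\|_F$, and $\|\cdot\|_*$ denote the operator, Frobenius, and nuclear norms, and $\langle \bS, \bY\rangle := \Tr(\bS^*\bY)$. The map $\Phi$ is self-adjoint for this inner product, preserves the order $\preceq$, and satisfies $\|\Phi(\bY)\| \leq \sigma^2\|\bY\|$.

\subsection{Linear algebra}

For $\bS, \bS' \succeq \bm 0$ and $\bY \succ \bm 0$, H\"older's inequality for the product $\bS^{1/2}\bY^{1/2} \cdot \bY^{-1/2}\bS'^{1/2}$ gives
\begin{equation}
\label{eq:holder}
\|\bS^{1/2}\bS'^{1/2}\|_*^2 \leq \langle \bS, \bY\rangle\,\langle \bS', \bY^{-1}\rangle.
\end{equation}
Taking $\bY = \bI$ shows that
\begin{equation}
\label{eq:fid}
\|\bS^{1/2}\Phi(\bS)^{1/2}\|_* \leq \sigma \quad\text{whenever } \bS \succeq \bm 0 \text{ and } \Tr\bS = 1.
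\end{equation}
We also use that $\bM \mapsto \Tr e^{\bM}$ is monotone for $\preceq$, and the following two facts about this function.

\begin{proposition}[Second-order expansion]
\label{prop:exp}
Let $\bM(h) = \bM + h\bE + h^2\bF + O(h^3)$ be a smooth curve of Hermitian matrices. The coefficient of $h^2$ in $\Tr e^{\theta\bM(h)}$ equals $\theta\Tr(e^{\theta\bM}\bF) + \frac{\theta^2}{2}q$ for some $0 \leq q \leq \Tr(e^{\theta\bM}\bE^2)$.
\end{proposition}

\begin{proof}
Work in an eigenbasis of $\bM$, with eigenvalues $\mu_a$. Duhamel's formula gives the claim with $q = \sum_{a,b}|E_{ab}|^2\int_0^1 e^{\theta(r\mu_a + (1-r)\mu_b)}\,dr$. By convexity, the integral is at most $\frac12(e^{\theta\mu_a} + e^{\theta\mu_b})$.
\end{proof}

\begin{theorem}[Stahl's theorem \cite{Sta13,Ere15}]
\label{thm:stahl}
For Hermitian $\bA, \bB$ there is a finite positive measure $\nu_{\bA,\bB}$ on $[\lambda_{\min}(\bB), \lambda_{\max}(\bB)]$ such that $\Tr e^{\bA + t\bB} = \int e^{tx}\,d\nu_{\bA,\bB}(x)$ for all $t \in \RR$.
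\end{theorem}

\noindent
Stahl's theorem is needed only for Corollary~\ref{cor:sums}.

\subsection{Gaussian analysis}

By \eqref{eq:params}, $\lambda_{\max}(\bX)$ is a $v$-Lipschitz function of $(g_1, \dots, g_n)$. We use Gaussian concentration and the Gaussian Poincar\'e and logarithmic Sobolev inequalities as in \cite{Led01}.

Consider $\CC^d$-valued functions $f$ of $(g_1, \dots, g_n)$, with the norm $\|f\|_{L^2}^2 = \EE\|f\|^2$. Let $\sH_k$ be the span of the Hermite polynomials of total degree $k$ with coefficients in $\CC^d$, and let $\sH_{\leq m} := \sH_0 \oplus \cdots \oplus \sH_m$. The derivative $\partial_i$ maps $\sH_k$ into $\sH_{k-1}$, its adjoint is $\partial_i^* = g_i - \partial_i$, and
\begin{equation}
\label{eq:ccr}
\partial_i\partial_j^* = \delta_{ij} + \partial_j^*\partial_i, \qquad \sum_i \|\partial_if\|_{L^2}^2 = k\|f\|_{L^2}^2 \quad\text{for } f \in \sH_k.
\end{equation}
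Deterministic matrices act on such functions pointwise. With $\fC := \sum_i \bA_i\partial_i^*$, multiplication by $\bX$ is the operator $\bA_0 + \fC + \fC^*$.

\begin{definition}[Truncations]
On $\sH_{\leq m}$, let $\fP_m$ be the orthogonal projection onto $\sH_m$, and set
\[ \fC_m := \fC(1 - \fP_m), \qquad \fG_m := \bA_0 + \fC_m + \fC_m^*. \]
\end{definition}

\noindent
Thus $\fG_m$ is the compression of $\bX$ to $\sH_{\leq m}$, and $\fG_mf = \bX f$ for $f \in \sH_{\leq m-1}$.

\section{Crossing inequalities}

The parameter $v$ enters our arguments through one estimate, for sums in which two pairs of indices cross. It is an operator form of the bound on the matrix alignment parameter in \cite[Section 4]{BBvH23}.

\begin{lemma}[Crossing inequality]
\label{lem:cross}
For any $\bY \in \CC^{d \times d}$ and $\bx_1, \dots, \bx_n \in \CC^d$,
\[ \sum_i \Big\|\sum_j \bA_j\bY\bA_i\bx_j\Big\|^2 \leq v^4\|\bY\|^2\sum_j\|\bx_j\|^2. \]
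The same holds when the $\bx_j$ are matrices and the Frobenius norm is used.
\end{lemma}

\begin{proof}
Let $\by_1, \dots, \by_n \in \CC^d$. For $a, b \in [d]$ put $\bP_b := \sum_j (\bx_j)_b\bA_j$ and $\bQ_a := \sum_i \overline{(\by_i)_a}\,\bA_i$. Then
\[ \sum_{i,j}\by_i^*\bA_j\bY\bA_i\bx_j = \sum_{a,b}\bm e_a^*\bP_b\bY\bQ_a\bm e_b. \]
The $(a,b)$ term has modulus at most $\|\bY\|\,\|\bP_b^*\bm e_a\|\,\|\bQ_a\bm e_b\|$. By Cauchy--Schwarz and \eqref{eq:params}, the sum has modulus at most
\[ \|\bY\|\Big(\sum_b\|\bP_b\|_F^2\Big)^{1/2}\Big(\sum_a\|\bQ_a\|_F^2\Big)^{1/2} \leq v^2\|\bY\|\Big(\sum_j\|\bx_j\|^2\Big)^{1/2}\Big(\sum_i\|\by_i\|^2\Big)^{1/2}. \]
Maximizing over the $\by_i$ proves the first claim. The second follows column by column.
\end{proof}

For creation operators on the full Fock space, the analogue of $\fC^*\bY\fC$ equals $\Phi(\bY)$ exactly. The crossing inequality shows that this identity nearly survives on polynomials of moderate degree.

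\begin{lemma}[Approximate freeness in low degree]
\label{lem:chaos}
For every Hermitian $\bY$, as operators on $\sH_{\leq m}$,
\[ \big\|\fC_m^*\bY\fC_m - \Phi(\bY)(1 - \fP_m)\big\| \leq mv^2\|\bY\|. \]
In particular, $\|\fC_m\|^2 \leq \sigma^2 + mv^2$.
\end{lemma}

\begin{proof}
The difference is self-adjoint, preserves each $\sH_k$, and vanishes on $\sH_m$. For $f \in \sH_k$ with $k < m$, the first relation in \eqref{eq:ccr} gives
\[ \big\langle f, (\fC^*\bY\fC - \Phi(\bY))f\big\rangle_{L^2} = \EE\sum_{i,j}(\partial_if)^*\bA_j\bY\bA_i\,\partial_jf. \]
By Lemma~\ref{lem:cross}, its modulus is at most $v^2\|\bY\|\sum_i\|\partial_if\|_{L^2}^2 = kv^2\|\bY\|\,\|f\|_{L^2}^2$.
\end{proof}

\section{Optimal upper bound}

We will run a Brownian motion from $\bA_0$ to $\bX$. The noise that has not yet been revealed is treated as free and is accounted for by Lehner's formula. We modify that formula in two ways. Replacing $\lambda_{\max}$ by a trace exponential makes the value smooth. Adding a small multiple of the identity map to $\Phi$ bounds the primal optimizer.

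\subsection{Regularized Lehner formula}

Fix $\theta > 0$ for this section.

\begin{definition}[Potential]
Let $\Psi(\bY) := \Phi(\bY) + v^2\bY$. For Hermitian $\bA$, $s > 0$, and $\bZ \succ \bm 0$, define
\[ \bM(\bA, s, \bZ) := \bA + \bZ^{-1} + s\Psi(\bZ), \qquad U(\bA, s) := \inf_{\bZ \succ \bm 0}\Tr e^{\theta\bM(\bA, s, \bZ)}. \]
\end{definition}

\begin{proposition}[Endpoint bounds]
\label{prop:ends}
We have $U(\bA, s) \geq \Tr e^{\theta\bA}$ and $U(\bA_0, 1) \leq d\,e^{\theta(\Lambda + 2v)}$.
\end{proposition}

\begin{proof}
The first bound holds because $\bM(\bA, s, \bZ) \succeq \bA$. For the second, given $\bZ \succ \bm 0$, put $\bZ' := (\bZ^{-1} + v)^{-1}$. Then $\bZ' \preceq \bZ$ and $\bZ' \preceq v^{-1}$, so
\[ \bM(\bA_0, 1, \bZ') \preceq \bA_0 + \bZ^{-1} + \Phi(\bZ) + 2v. \]
Now take the infimum over $\bZ$ and use \eqref{eq:primal}.
\end{proof}

\subsection{Complementary slackness}

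The normalized matrix exponential at the optimum plays the role of the dual variable, and it satisfies an analogue of \eqref{eq:slack}.

\begin{lemma}[Optimality conditions]
\label{lem:slack}
The infimum defining $U(\bA, s)$ is attained at a unique $\bZ$, and $U$ is smooth for $s > 0$. For this $\bZ$, let $\bS := e^{\theta\bM(\bA, s, \bZ)}/U(\bA, s)$, so that $\bS \succ \bm 0$ and $\Tr\bS = 1$. Then
\begin{align}
\bS &= s\,\bZ\Psi(\bS)\bZ, \label{eq:slack2} \\
\partial_sU &= \theta U\,\langle \bS, \Psi(\bZ)\rangle. \label{eq:ds}
\end{align}
Moreover,
\begin{equation}
\label{eq:three}
s\,\langle \bS, \Phi(\bZ^2)\rangle \leq 1, \qquad sv^2\,\bZ\bS\bZ \preceq \bS, \qquad sv^2\|\bZ\|^2 \leq 1.
\end{equation}
\end{lemma}

\begin{proof}
The largest eigenvalue of $\bM(\bA, s, \bZ)$ is at least $\lambda_{\min}(\bA) + \max\{\|\bZ^{-1}\|, sv^2\|\bZ\|\}$. Hence the infimum is attained in the open cone $\{\bZ \succ \bm 0\}$.

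Along a line $\bZ + h\bH$ with $\bH \neq \bm 0$ Hermitian, the coefficient of $h^2$ in $\bM$ is $\bZ^{-1}\bH\bZ^{-1}\bH\bZ^{-1}$. This matrix is positive semidefinite and nonzero. By Proposition~\ref{prop:exp}, the objective has a positive definite Hessian in $\bZ$ everywhere. The minimizer is therefore unique, and it is smooth in $(\bA, s)$ by the implicit function theorem.

The gradient of the objective in $\bZ$ is $\theta U(-\bZ^{-1}\bS\bZ^{-1} + s\Psi(\bS))$, and its vanishing is \eqref{eq:slack2}. Since this gradient vanishes, $\partial_sU$ may be computed with $\bZ$ held fixed, which gives \eqref{eq:ds}.

Written out, \eqref{eq:slack2} says that $\bS = s\bZ\Phi(\bS)\bZ + sv^2\bZ\bS\bZ$, a sum of two positive semidefinite matrices. The trace of the first is $s\langle \bS, \Phi(\bZ^2)\rangle$, which is thus at most $\Tr\bS = 1$. The second is at most $\bS$. Finally, if $\bZ\bu = z\bu$ with $\bu \neq \bm 0$, then $sv^2z^2\,\bu^*\bS\bu \leq \bu^*\bS\bu$, and $\bu^*\bS\bu > 0$.
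\end{proof}

\subsection{Drift estimate}

Write $D_i^2U(\bA, s)$ for the second derivative of $h \mapsto U(\bA + h\bA_i, s)$ at $h = 0$.

\begin{lemma}[Drift estimate]
\label{lem:drift}
For all Hermitian $\bA$ and all $s > 0$,
\[ \frac12\sum_{i=1}^n D_i^2U \leq \partial_sU + 2\theta^2v^2\,U. \]
\end{lemma}

\begin{proof}
Let $\bZ$ and $\bS$ be as in Lemma~\ref{lem:slack}. For small $h$, we absorb the perturbation $h\bA_i$ into the term $\bZ^{-1}$ by using the feasible point
\[ \bZ_i(h) := (\bZ^{-1} - h\bA_i)^{-1} = \bZ + h\,\bZ\bA_i\bZ + h^2\,\bZ\bA_i\bZ\bA_i\bZ + O(h^3). \]
Then $\bM(\bA + h\bA_i, s, \bZ_i(h)) = \bM(\bA, s, \bZ) + h\bE_i + h^2\bF_i + O(h^3)$, where
\[ \bE_i := s\Psi(\bZ\bA_i\bZ), \qquad \bF_i := s\Psi(\bZ\bA_i\bZ\bA_i\bZ). \]
The objective at $\bZ_i(h)$ is at least $U(\bA + h\bA_i, s)$, with equality at $h = 0$. Its second derivative at $0$ is therefore at least $D_i^2U$. Proposition~\ref{prop:exp} gives
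\begin{equation}
\label{eq:twoterms}
\frac12\sum_iD_i^2U \leq \theta U\sum_i\langle \bS, \bF_i\rangle + \frac{\theta^2}{2}U\sum_i\|\bE_i\bS^{1/2}\|_F^2.
\end{equation}

Complementary slackness evaluates the first sum exactly. Since $\Psi$ is self-adjoint,
\[ \sum_i\langle \bS, \bF_i\rangle = \big\langle s\Psi(\bS), \bZ\Phi(\bZ)\bZ\big\rangle = \big\langle s\bZ\Psi(\bS)\bZ, \Phi(\bZ)\big\rangle = \langle \bS, \Phi(\bZ)\rangle. \]
By \eqref{eq:ds} and $\Phi(\bZ) \preceq \Psi(\bZ)$, the first term of \eqref{eq:twoterms} is at most $\partial_sU$.

For the second sum, split $\bE_i = s\Phi(\bZ\bA_i\bZ) + sv^2\bZ\bA_i\bZ$. We apply Lemma~\ref{lem:cross} with $\bY = \bZ$ and $\bx_j = \bZ\bA_j\bS^{1/2}$, for which $\sum_j\|\bx_j\|_F^2 = \langle \bS, \Phi(\bZ^2)\rangle$. By the first and third bounds of \eqref{eq:three},
\[ \sum_i\big\|s\Phi(\bZ\bA_i\bZ)\bS^{1/2}\big\|_F^2 \leq s^2v^4\|\bZ\|^2\langle \bS, \Phi(\bZ^2)\rangle \leq v^2. \]
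By the second and first bounds of \eqref{eq:three},
\[ \sum_i\big\|sv^2\bZ\bA_i\bZ\bS^{1/2}\big\|_F^2 = s^2v^4\big\langle \bZ\bS\bZ, \Phi(\bZ^2)\big\rangle \leq sv^2\langle \bS, \Phi(\bZ^2)\rangle \leq v^2. \]
The triangle inequality yields $\sum_i\|\bE_i\bS^{1/2}\|_F^2 \leq 4v^2$, and substituting into \eqref{eq:twoterms} finishes the proof.
\end{proof}

\subsection{Brownian interpolation: Proof of Theorem~\ref{thm:upper}}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $b_1, \dots, b_n$ be independent standard Brownian motions and set $\bX_t := \bA_0 + \sum_ib_i(t)\bA_i$, so that $\bX_1$ has the law of $\bX$. By It\^o's formula and Lemma~\ref{lem:drift}, the process
\[ e^{-2\theta^2v^2t}\,U(\bX_t, 1 - t), \qquad 0 \leq t < 1, \]
is a local supermartingale. It is nonnegative, so it is a supermartingale. Proposition~\ref{prop:ends} then gives, for $t < 1$,
\[ \EE\Tr e^{\theta\bX_t} \leq \EE\,U(\bX_t, 1 - t) \leq e^{2\theta^2v^2}U(\bA_0, 1) \leq d\exp\big(\theta(\Lambda + 2v) + 2\theta^2v^2\big). \]
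Letting $t \to 1$ and using Fatou's lemma proves \eqref{eq:mgf}.

The tail bound is Markov's inequality with $\theta = t/(4v^2)$. Jensen's inequality gives
\[ \EE\lambda_{\max}(\bX) \leq \Lambda + 2v + \theta^{-1}\log d + 2\theta v^2, \]
and we take the infimum over $\theta$. For the norm, we argue in the same way from $e^{\theta\|\bX\|} \leq \Tr e^{\theta\bX} + \Tr e^{-\theta\bX}$, noting that the free model of $-\bX$ is $-\fX$.
\end{proof}

\section{Dimension-free lower bound: Proof of Theorem~\ref{thm:lower}}

We compare both $\EE\lambda_{\max}(\bX)$ and $\Lambda$ with $\lambda_m := \lambda_{\max}(\fG_m)$, where $m \geq 0$ is an integer.

\begin{lemma}
\label{lem:lm1}
We have $\lambda_m \leq \EE\lambda_{\max}(\bX) + 2v\sqrt m$.
\end{lemma}

\begin{proof}
Let $f \in \sH_{\leq m}$ be a leading eigenvector of $\fG_m$ with $\|f\|_{L^2} = 1$. Then $\rho := \|f\|^2$ is a probability density for the Gaussian measure, and $\lambda_m = \EE[f^*\bX f] \leq \EE[\rho\,\lambda_{\max}(\bX)]$. The logarithmic Sobolev inequality and \eqref{eq:ccr} give $\Ent(\rho) \leq 2\sum_i\|\partial_if\|_{L^2}^2 \leq 2m$.

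Let $L := \lambda_{\max}(\bX) - \EE\lambda_{\max}(\bX)$. By the variational formula for entropy and Gaussian concentration, for every $t > 0$,
\[ t\,\EE[\rho L] \leq \Ent(\rho) + \log\EE e^{tL} \leq 2m + t^2v^2/2. \]
Dividing by $t$ and taking the infimum gives $\EE[\rho L] \leq 2v\sqrt m$.
\end{proof}

For the other comparison, we run a Riccati iteration that dominates the Schur complements of $\fG_m$, and we test the iterates against the dual optimizer in \eqref{eq:dual}.

\begin{lemma}
\label{lem:lm2}
We have $\Lambda \leq \lambda_m + 2v\sqrt m + \pi^2\sigma/(m+2)^2$.
\end{lemma}

\begin{proof}
Fix $\eta > 0$ and put $\mu := \lambda_m + \eta$. The operator $\mu - \fG_m$ is block tridiagonal and is at least $\eta$. Compress it to $\sH_k \oplus \cdots \oplus \sH_m$, and let $\fY_k$ be the Schur complement of this compression onto $\sH_k$. Then $\fY_k \succeq \eta$ and
\[ \fY_m = \mu - \bA_0, \qquad \fY_k = \mu - \bA_0 - \fC^*\fY_{k+1}^{-1}\fC \quad (k < m). \]
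Set $c := \mu + mv^2/\eta$, and define $d \times d$ matrices by
\[ \bY_m := c - \bA_0, \qquad \bY_k := c - \bA_0 - \Phi(\bY_{k+1}^{-1}) \quad (k < m). \]

We claim that $\bY_k \succeq \fY_k$ as operators on $\sH_k$. This implies $\bY_k \succeq \eta$, so the recursion is well defined. The claim is clear for $k = m$. If it holds for $k + 1$, then $\fY_{k+1}^{-1} \succeq \bY_{k+1}^{-1}$ and $\|\bY_{k+1}^{-1}\| \leq 1/\eta$. Lemma~\ref{lem:chaos} gives
\[ \fC^*\fY_{k+1}^{-1}\fC \succeq \Phi(\bY_{k+1}^{-1}) - mv^2/\eta \quad\text{on } \sH_k, \]
which proves the claim for $k$.

Now let $\bS$ attain the maximum in \eqref{eq:dual} and put $F := \|\bS^{1/2}\Phi(\bS)^{1/2}\|_*$, so that $\Lambda = \langle \bA_0, \bS\rangle + 2F$. The weights $w_k := \sin\frac{\pi(k+1)}{m+2}$, for $0 \leq k \leq m$, satisfy
\[ \sum_{k<m}w_kw_{k+1} = \cos\Big(\frac{\pi}{m+2}\Big)\sum_{k \leq m}w_k^2. \]
Pair the definition of $\bY_k$ with $w_k^2\bS$ and sum over $k$. Dropping the nonnegative term $w_0^2\langle \bS, \bY_0\rangle$, we get
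\[ \big(c - \langle \bA_0, \bS\rangle\big)\sum_{k \leq m}w_k^2 \geq \sum_{k<m}\Big(w_{k+1}^2\langle \bS, \bY_{k+1}\rangle + w_k^2\langle \Phi(\bS), \bY_{k+1}^{-1}\rangle\Big) \geq 2F\sum_{k<m}w_kw_{k+1}. \]
The last step uses the arithmetic-geometric mean inequality and \eqref{eq:holder}. By \eqref{eq:fid},
\[ \Lambda - c \leq 2F\Big(1 - \cos\frac{\pi}{m+2}\Big) \leq \frac{\pi^2\sigma}{(m+2)^2}. \]
Since $c = \lambda_m + \eta + mv^2/\eta$, the lemma follows by taking the infimum over $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The two lemmas give $\Lambda - \EE\lambda_{\max}(\bX) \leq 4v\sqrt m + \pi^2\sigma/(m+2)^2$. For $m = \lfloor(\sigma/v)^{2/5}\rfloor$, the right-hand side is at most $(4 + \pi^2)\sigma^{1/5}v^{4/5}$, and $4 + \pi^2 < 14$.
\end{proof}

\section{Absence of outliers}

A polynomial of degree $m$ in $\bX$, applied to a constant vector, never leaves $\sH_{\leq m}$. Spectral information about a truncation therefore bounds the expected trace of the square of such a polynomial.

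\subsection{Warmup: Proof of Theorem~\ref{thm:tw}}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
Put $x := (v^2t/\sigma^2)^{2/3} \leq 1$ and $m := \lceil t/\sqrt x\rceil \leq 2t/\sqrt x$. Then $mv^2/\sigma^2 \leq 2x$. Since $\bA_0 = \bm 0$, Lemma~\ref{lem:chaos} gives
\[ \|\fG_m\| \leq 2\sqrt{\sigma^2 + mv^2} \leq 2\sigma(1 + x) =: r. \]
Let $T_m$ be the Chebyshev polynomial of degree $m$. Viewing $\bm e_a$ as a constant function, we have $T_m(\bX/r)\bm e_a = T_m(\fG_m/r)\bm e_a$. As $|T_m| \leq 1$ on $[-1, 1]$, summing over $a$ gives $\EE\Tr T_m(\bX/r)^2 \leq d$.

If $\|\bX\| \geq r\cosh(t/m)$, then $\Tr T_m(\bX/r)^2 \geq \cosh^2t \geq e^{2t}/4$. This event thus has probability at most $4de^{-2t}$. Finally $t/m \leq \sqrt x \leq 1$, so $r\cosh(t/m) \leq 2\sigma(1 + x)^2 \leq 2\sigma + 6\sigma x$.
\end{proof}

\subsection{General gaps: Proof of Theorem~\ref{thm:gaps}}

Inside a gap, the role of the primal certificate passes to the matrix
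\[ \bZ(\lambda) := (\mathrm{id} \otimes \tau)\big[(\lambda - \fX)^{-1}\big], \]
which is Hermitian but may be indefinite. For nonreal $\lambda$ it solves the matrix Dyson equation \cite{Leh99,HT05}
\begin{equation}
\label{eq:mde}
\big(\lambda - \bA_0 - \Phi(\bZ)\big)\bZ = \bI.
\end{equation}
By continuity, the equation also holds for real $\lambda \notin \spec(\fX)$. In the rest of this section we assume $\|\bA_0\| \leq 1$ and $\sigma \leq 1$, and we set
\[ \delta := \varepsilon^7/256, \qquad K := 10/\varepsilon, \qquad m := \lfloor\varepsilon\delta/(2v^2)\rfloor. \]

\begin{lemma}
\label{lem:gap}
Let $\lambda \in [-5, 5]$ have distance at least $\varepsilon$ from $\spec(\fX)$, and let $\bZ := \bZ(\lambda)$. Then the self-adjoint operator
\[ \fL := \lambda - \fG_{2m} - \Phi(\bZ)\fP_{2m} \]
on $\sH_{\leq 2m}$ has all its eigenvalues in $\{x : \delta \leq |x| \leq K\}$.
\end{lemma}

\begin{proof}
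We have $\|\bZ\| \leq 1/\varepsilon$ and, by Lemma~\ref{lem:chaos}, $\|\fC_{2m}\| \leq \sqrt2$. Hence $\|\fL\| \leq 6 + 2\sqrt2 + 1/\varepsilon \leq K$.

Put $\fT := \bZ\fC_{2m}$. Expanding the product below and using \eqref{eq:mde} and Lemma~\ref{lem:chaos} gives
\begin{equation}
\label{eq:factor}
(1 - \fT)^*\bZ^{-1}(1 - \fT) = \fL + \fE, \qquad \|\fE\| \leq 2mv^2/\varepsilon \leq \delta.
\end{equation}

To invert $1 - \fT$, let $\bQ := -\bZ'(\lambda) = (\mathrm{id} \otimes \tau)[(\lambda - \fX)^{-2}]$, which satisfies $\bm 0 \preceq \bQ \preceq \varepsilon^{-2}$. Let $\bP := \bI + \Phi(\bQ)$, so that $1 \preceq \bP \preceq 2\varepsilon^{-2}$. Differentiating $\bZ^{-1} = \lambda - \bA_0 - \Phi(\bZ)$ shows that $\bQ = \bZ\bP\bZ$. By Lemma~\ref{lem:chaos} and $2mv^2\varepsilon^{-2} \leq \frac12$,
\[ \fT^*\bP\fT = \fC_{2m}^*\bQ\fC_{2m} \preceq \Phi(\bQ) + \tfrac12 = \bP - \tfrac12 \preceq (1 - \varepsilon^2/4)\bP. \]
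Thus $\|\bP^{1/2}\fT\bP^{-1/2}\| \leq 1 - \varepsilon^2/8$, and so $\|(1 - \fT)^{-1}\| \leq 8\sqrt2\,\varepsilon^{-3}$.

By \eqref{eq:factor}, $\|(\fL + \fE)^{-1}\| \leq 128\,\varepsilon^{-7} = 1/(2\delta)$. Since $\|\fE\| \leq \delta$, every eigenvalue of $\fL$ has modulus at least $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaps}]
We may assume $v \leq \frac12$, since otherwise the bound is trivial for large $C$. By \eqref{eq:dual} and \eqref{eq:fid}, $\|\fX\| \leq 3$. Theorem~\ref{thm:upper}, applied to $\pm\bX$, gives $\PP[\|\bX\| > 5] \leq 2de^{-1/(8v^2)}$.

Let $\lambda$ and $\fL$ be as in Lemma~\ref{lem:gap}, and put $q(x) := (1 - x^2/K^2)^m$. The operator $\fL$ agrees with multiplication by $\lambda - \bX$ on $\sH_{\leq 2m-1}$, so $q(\lambda - \bX)\bm e_a = q(\fL)\bm e_a$ for each $a$. Therefore
\[ \EE\Tr q(\lambda - \bX)^2 \leq d\,(1 - \delta^2/K^2)^{2m}. \]
If $\bX$ has an eigenvalue within $\delta/2$ of $\lambda$, the trace is at least $(1 - \delta^2/(4K^2))^{2m}$. By Markov's inequality, this happens with probability at most $d\exp(-m\delta^2/K^2)$.

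The set of admissible $\lambda$ has a $(\delta/2)$-net consisting of at most $21/\delta$ of its own points. A union bound over this net, together with $m \geq \varepsilon\delta/(2v^2) - 1$, completes the proof.
\end{proof}

\section{Applications}

\subsection{Strong asymptotic freeness: Proof of Corollary~\ref{cor:strong}}

\begin{proof}
Write $\bH = (\bH_1, \dots, \bH_r)$ and $\fs = (\fs_1, \dots, \fs_r)$. The linearization theorem of Haagerup and Thorbj\o rnsen \cite{HT05}, in the form used in \cite[Section 7]{BBvH23}, says the following. Suppose that for all Hermitian $\bB_0, \dots, \bB_r$ of any fixed size and all $\varepsilon > 0$, almost surely for large $d$,
\begin{equation}
\label{eq:pencil}
\spec\Big(\bB_0 \otimes \bI + \sum_k\bB_k \otimes \bH_k\Big) \subseteq \spec\Big(\bB_0 \otimes 1 + \sum_k\bB_k \otimes \fs_k\Big) + [-\varepsilon, \varepsilon].
\end{equation}
Then $\limsup_d\|p(\bH)\| \leq \|p(\fs)\|$ almost surely, for every polynomial $p$.

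The Gaussian matrix on the left of \eqref{eq:pencil} has $\sigma^2 = \|\sum_{k \geq 1}\bB_k^2\|$ and $v \leq \sum_{k \geq 1}\|\bB_k\|_F\,v(\bH_k)$. By isotropy, its map $\Phi$ sends $\bB \otimes \bI$ to $(\sum_{k \geq 1}\bB_k\bB\bB_k) \otimes \bI$. Its free model therefore has the same moments as the operator on the right of \eqref{eq:pencil}. Since the traces are faithful, the two have the same spectrum. After a fixed rescaling, Theorem~\ref{thm:gaps} bounds the probability that \eqref{eq:pencil} fails by $O(de^{-c/v^2})$. This is summable in $d$ because $v^2\log d \to 0$, and the Borel--Cantelli lemma gives the upper bound.

For the lower bound, \cite[Theorem 2.10]{BBvH23} shows that $v(\bH_k) \to 0$ already implies $\EE\,d^{-1}\Tr p(\bH) \to \tau(p(\fs))$ for every $p$. By the Poincar\'e inequality and the same convergence for the cyclic derivatives of $p$, the variance of $d^{-1}\Tr p(\bH)$ is $O(\max_kv(\bH_k)^2/d)$. So normalized traces converge in probability. We conclude from $\|p(\bH)\|^{2j} \geq d^{-1}\Tr(p^*p)^j(\bH)$ and $\tau((p^*p)^j(\fs))^{1/(2j)} \to \|p(\fs)\|$ as $j \to \infty$.
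\end{proof}

\subsection{Spiked matrix models: Proof of Corollary~\ref{cor:bbp}}

\begin{proof}
For isotropic noise with $v \to 0$, the edge $\Lambda$ of the free model of $\beta\bu\bu^{\top} + \bH$ converges to $B(\beta)$. This is a special case of \cite[Theorem 2.7]{BCSvH24}, reproved with dual certificates in \cite[Section 7.3]{Kun26}. Here $\sigma = 1$, so Theorems~\ref{thm:upper} and~\ref{thm:lower} give $\EE\lambda_{\max} - \Lambda \to 0$. The variance of $\lambda_{\max}$ is at most $v^2$, and the first limit follows.

The second limit follows by convexity, as in \cite{BCSvH24}. The function $\beta \mapsto \lambda_{\max}(\beta\bu\bu^{\top} + \bH)$ is convex and has $\langle \bu, \widehat{\bu}\rangle^2$ as a subgradient. This subgradient lies between the left and right difference quotients of any small step $h > 0$, which converge in probability to those of $B$. Since $B$ is differentiable, letting $h \to 0$ gives the limit $B'(\beta) = \max\{0, 1 - \beta^{-2}\}$.
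\end{proof}

\subsection{Independent sums: Proof of Corollary~\ref{cor:sums}}

The use of Stahl's theorem to replace summands by Gaussians is due to Tropp \cite{Tro26}. We include the short argument for completeness.

\begin{proof}
For the first part, Theorem~\ref{thm:stahl} shows that $\EE\Tr e^{\bA + \xi_i\bB} \leq \EE\Tr e^{\bA + g_i\bB}$ for all fixed Hermitian $\bA$ and $\bB$. Replacing the variables one at a time transfers \eqref{eq:mgf}, and with it the other bounds.

For the second part, let $0 < \theta \leq 1/R$ and define $\kappa \geq 1$ by $\kappa^2 := 2(e^{\theta R} - 1 - \theta R)/(\theta R)^2$. Then $\kappa^2 \leq 1 + \theta R/2$, and
\[ e^x \leq 1 + x + \kappa^2x^2/2 \quad\text{for all } x \leq \theta R. \]
For fixed $\bA$, differentiating the identity of Theorem~\ref{thm:stahl} shows that $\int x\,d\nu_{\bA,\bB}$ is linear in $\bB$ and that $q_{\bA}(\bB) := \int x^2\,d\nu_{\bA,\bB}$ is a quadratic form in $\bB$. Let $\bm\Gamma_k$ be independent centered Gaussian matrices with the covariances of the $\bW_k$. Then
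\[ \EE\Tr e^{\bA + \theta\bW_k} \leq \Tr e^{\bA} + \frac{\kappa^2}{2}\EE\,q_{\bA}(\theta\bW_k) = \Tr e^{\bA} + \frac{\kappa^2}{2}\EE\,q_{\bA}(\theta\bm\Gamma_k) \leq \EE\Tr e^{\bA + \kappa\theta\bm\Gamma_k}. \]
The last step uses the symmetry of $\bm\Gamma_k$ and $\cosh y \geq 1 + y^2/2$. Replacing the summands one at a time gives
\[ \EE\Tr e^{\theta\bY} \leq \EE\Tr\exp\Big(\theta\bA_0 + \theta\kappa\sum_k\bm\Gamma_k\Big). \]

Scaling the noise by $\kappa$ multiplies $v$ by $\kappa$. By \eqref{eq:dual} and \eqref{eq:fid}, it raises $\Lambda$ by at most $2(\kappa - 1)\sigma \leq \theta R\sigma/2$. Since $\kappa^2 \leq \frac32$, the bound \eqref{eq:mgf} yields
\[ \EE\Tr e^{\theta\bY} \leq d\exp\big(\theta(\Lambda + 3v) + \theta^2w^2\big), \qquad w^2 := 3v^2 + R\sigma/2. \]
Markov's inequality with $\theta = \min\{\sqrt t/w, 1/R\}$ now gives $\PP[\lambda_{\max}(\bY) \geq \Lambda + 3v + 2w\sqrt t + Rt] \leq de^{-t}$.
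\end{proof}

\section{Contributions by artificial intelligence}

The proofs and the text of this paper were produced by an AI language model. They have not been refereed or formally verified.

\begin{thebibliography}{BCSvH24}

\bibitem[AW02]{AW02} R.~Ahlswede and A.~Winter. Strong converse for identification via quantum channels. \emph{IEEE Trans. Inform. Theory} 48, 2002.

\bibitem[BB21]{BB21} A.~S. Bandeira and M.~T. Boedihardjo. The spectral norm of Gaussian matrices with correlated entries. arXiv:2104.02662, 2021.

\bibitem[BBvH23]{BBvH23} A.~S. Bandeira, M.~T. Boedihardjo, and R.~van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234, 2023.

\bibitem[BCSvH24]{BCSvH24} A.~S. Bandeira, G.~Cipolloni, D.~Schr\"oder, and R.~van Handel. Matrix concentration inequalities and free probability II. Two-sided bounds and applications. arXiv:2406.11453, 2024.

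\bibitem[BDG01]{BDG01} G.~Ben Arous, A.~Dembo, and A.~Guionnet. Aging of spherical spin glasses. \emph{Probab. Theory Related Fields} 120, 2001.

\bibitem[BrvH24a]{BrvH24a} T.~Brailovskaya and R.~van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.} 34, 2024.

\bibitem[BrvH24b]{BrvH24b} T.~Brailovskaya and R.~van Handel. Extremal random matrices with independent entries and matrix superconcentration inequalities. arXiv:2401.06284, 2024.

\bibitem[BSS12]{BSS12} J.~Batson, D.~A. Spielman, and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41, 2012.

\bibitem[BvH16]{BvH16} A.~S. Bandeira and R.~van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \emph{Ann. Probab.} 44, 2016.

\bibitem[EJ26]{EJ26} E.~Ezeunala and H.~Jiang. Kadison--Singer in deterministic polynomial time. arXiv:2609.17266, 2026.

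\bibitem[Ere15]{Ere15} A.~Eremenko. Herbert Stahl's proof of the BMV conjecture. \emph{Sb. Math.} 206, 2015.

\bibitem[HT03]{HT03} U.~Haagerup and S.~Thorbj\o rnsen. Random matrices with complex Gaussian entries. \emph{Expo. Math.} 21, 2003.

\bibitem[HT05]{HT05} U.~Haagerup and S.~Thorbj\o rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162, 2005.

\bibitem[Kat26a]{Kat26a} T.~Kathuria. A walk from free probability to matrix discrepancy I: Matrix Spencer. arXiv:2609.18914, 2026.

\bibitem[Kat26b]{Kat26b} T.~Kathuria. A walk from free probability to matrix discrepancy II: Weaver's problem and the Kadison--Singer conjecture. arXiv:2609.18913, 2026.

\bibitem[Kun26]{Kun26} D.~Kunisky. Lehner's operator norm formulas, semidefinite programming, and spiked matrix models. arXiv:2606.14687, 2026.

\bibitem[Led01]{Led01} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

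\bibitem[Leh99]{Leh99} F.~Lehner. Computing norms of free operators with matrix coefficients. \emph{Amer. J. Math.} 121, 1999.

\bibitem[Sta13]{Sta13} H.~R. Stahl. Proof of the BMV conjecture. \emph{Acta Math.} 211, 2013.

\bibitem[Tro12]{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.

\bibitem[Tro18]{Tro18} J.~A. Tropp. Second-order matrix concentration inequalities. \emph{Appl. Comput. Harmon. Anal.} 44, 2018.

\bibitem[Tro26]{Tro26} J.~A. Tropp. Comparison theorems for the extreme eigenvalues of a random symmetric matrix. Preprint, 2026.

\bibitem[WLZ26]{WLZ26} R.~Wang, L.~C. Lau, and H.~Zhou. Derandomizing matrix concentration inequalities from free probability. arXiv:2601.08111, 2026.

\end{thebibliography}

\end{document}
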